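\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\PP{\mathbb P}
\def\KK{\mathcal K}
\def\LL{\mathcal L}
\def\OO{\mathcal O}
\def\sl{\mathfrak{sl}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\title[Decomposition and purity for endomorphisms]
{Decomposition, purity and hard Lefschetz for endomorphisms of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We extend Serre's K\"ahler analogue of the Weil conjectures from polarized
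endomorphisms to all surjective endomorphisms of a compact K\"ahler manifold.
After passing to a graded space, the cohomology becomes a representation of a
product of copies of $\sl_2$, and the endomorphism acts by a diagonal element
times a unitary operator, up to a scalar. We deduce a purity theorem: at most
$h^{p-i-1,q-i-1}$ eigenvalues on $H^{p,q}$ have modulus greater than
$\sqrt{\lambda_i\lambda_{p+q-i}}$, where the $\lambda_j$ are the dynamical
degrees. The decomposition also holds in intersection cohomology.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $f:X\to X$ be a surjective holomorphic self-map of a compact connected
K\"ahler manifold. If $f^*$ multiplies some K\"ahler class by a number $q$,
Serre \cite{Se} proved that $f$ behaves like a Frobenius morphism: its
eigenvalues on $H^k(X)$ have modulus $q^{k/2}$. In general there is no such
class, and many moduli occur in a single degree.

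In the theory of weights, purity comes together with hard Lefschetz and with
the decomposition theorem \cite{BBD}. El Zein, L\^e and Ye \cite{ELY} treat
these three statements for a projective morphism within one induction, whose
decisive step uses a polarization. We show here that all three have analogues
for an arbitrary endomorphism $f$, even when $f$ preserves no fibration. The
induction runs over successive quotients of the K\"ahler cone instead of
strata.

The first result (theorem \ref{A} and corollary \ref{blocks}) says that the
spectrum of $f^*$ is a union of blocks, each shaped like the spectrum of a
product of power maps on a product of projective spaces. The second
(theorem \ref{B}) bounds the number of large eigenvalues in each bidegree by a
Hodge number of lower degree.

\subsubsection{Origin of the problem}
Write $\lambda_k$ for the spectral radius of $f^*$ on $H^{k,k}(X)$. Dinh
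\cite{Di} proved that the eigenvalues on $H^{p,q}$ have modulus at most
$\sqrt{\lambda_p\lambda_q}$. Truong \cite{Tr} proved that $\lambda_1$ is a
simple eigenvalue on $H^{1,1}$ when $\lambda_1^2>\lambda_2$. Simplicity of the
dominant eigenvalue in higher degree is a standing hypothesis in
equidistribution theory \cite{DS2}. Lo Bianco \cite{LB} described the spectrum
of automorphisms of threefolds.

For rational and meromorphic maps, the asymptotics of the $k$-th degrees of
the iterates when $\lambda_k^2>\lambda_{k-1}\lambda_{k+1}$ are due to Dang and
Favre \cite{DF} for $k=1$ and to Hu \cite{Hu} for all $k$. These results
concern intersection numbers of $(1,1)$-classes. Ours are restricted to
holomorphic maps, but they apply to every eigenvalue on the whole cohomology.

The device of choosing nef eigenclasses one after another, each modulo the
previous ones, comes from Dinh--Sibony \cite{DS1} and Zhang \cite{Zh}.

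\subsubsection{The role of Hodge theory}
Each step of the induction degenerates a K\"ahler class to a nef one
(theorem \ref{step}). This step is not new. It is a form of the results of
Cattani, Kaplan and Schmid \cite{CK,CKS} and of Kashiwara and Kawai \cite{KK}
on nilpotent orbits; see also \cite{Ca,dCM,AHL}. We include a direct proof in
the form we need. The new point is that the step can be iterated
equivariantly until the endomorphism becomes unitary.

Positivity is used throughout. We prove nothing in positive or mixed
characteristic, and in particular nothing on the open problem of local purity
over $p$-adic bases.

\subsubsection{Plan}
The remainder of this section contains the statements. Granting the inductive
step, we prove the decomposition in section 2 and purity in section 3. The
inductive step is proved in section 4. Singular varieties are treated in
section 5.

\subsection{Statements}
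Let $n\ge 1$ be the dimension of $X$ and $d$ the topological degree of $f$.
Eigenvalues are counted with algebraic multiplicity, and $h^{p,q}=0$ if an
index is negative. For $m\in\Z^r$ we put $|m|=\sum m_j$ (a sum with signs) and
$\mu^m=\prod\mu_j^{m_j}$. The standard basis of $\Z^r$ is $(e_j)$.

\begin{thm}[Decomposition]\label{A}
There exist real numbers $\mu_1\ge\dots\ge\mu_r>0$ with $r\le h^{1,1}$, and
classes $\theta_j\in H^{1,1}(X,\R)$, with $\theta_j$ a generalized eigenvector
of $f^*$ for the eigenvalue $\mu_j$. There exists also a finite decreasing
filtration $\Fil$ of $H^*(X,\C)$ by $f^*$-stable bigraded subspaces, indexed
by $\Z^r$ in lexicographic order. The graded space $\Gr=\bigoplus_m\Gr^m$ has
the following properties.

i) The piece $\Gr^m$ lies in degree $n+|m|$. Cup product with $\theta_j$ maps
$\Fil^m$ to $\Fil^{m+2e_j}$. The induced operators
$L_j:\Gr^m\to\Gr^{m+2e_j}$ satisfy $f^*L_j=\mu_jL_jf^*$.

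ii) Hard Lefschetz holds in each variable: if $m_j\ge0$, then
\[
L_j^{m_j}:\Gr^{m-2m_je_j}\overset{\sim}{\longrightarrow}\Gr^m .
\]

iii) There is a Hermitian inner product on $\Gr$ for which the $\Gr^m$ are
orthogonal and $f^*$ acts on $\Gr^m$ as a unitary operator multiplied by
\[
\rho(m):=\sqrt{d\,\mu^m}.
\]
Let $\Lambda_j$ be the adjoint of $L_j$, and let $h_j$ act on $\Gr^m$ by
$m_j$. Then the $(L_j,h_j,\Lambda_j)$ are commuting $\sl_2$-triples.
\end{thm}

\begin{cor}\label{blocks}
The eigenvalues of $f^*$ on $H^*(X,\C)$ can be partitioned into blocks of the
following form. A block is given by a bidegree $(p,q)$, a vector $a\in\N^r$
and a complex number $\beta$, subject to
\[
p+q+|a|=n,\qquad |\beta|^2\mu^a=d .
\]
It consists of one eigenvalue $\beta\mu^b$ on $H^{p+|b|,q+|b|}$ for each
$b\in\N^r$ with $b_j\le a_j$ for all $j$.
\end{cor}

Up to the factor $\beta$, a block is the spectrum of a self-map of
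$\PP^{a_1}\times\dots\times\PP^{a_r}$ that multiplies the hyperplane classes
by $\mu_1,\dots,\mu_r$, except that the $\mu_j$ need not be integers.

\subsection{Purity}
Exactly one block contains $H^0(X)$. We call it the principal block. It
determines the dynamical degrees $\lambda_k$.

\begin{prop}\label{principal}
Let $a$ be the vector of the principal block. Let $\nu_1\ge\dots\ge\nu_n$ be
the list in which each $\mu_j$ is repeated $a_j$ times. Then
$\lambda_k=\nu_1\cdots\nu_k$ for all $k$.
\end{prop}

For projective $X$, the fact that the ratios $\lambda_k/\lambda_{k-1}$ are
eigenvalues on divisor classes is due to Xie; see \cite{XY}. The other blocks
may involve numbers $\mu_j$ which are not among these ratios. They are
nevertheless controlled by the dynamical degrees.

\begin{thm}[Purity]\label{B}
Let $\max(0,p+q-n)\le i\le\min(p,q)$. With at most $h^{p-i-1,q-i-1}$
exceptions, the eigenvalues $\alpha$ of $f^*$ on $H^{p,q}(X)$ satisfy
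\[
|\alpha|\le\sqrt{\lambda_i\,\lambda_{p+q-i}} .
\]
\end{thm}

For $i=\min(p,q)$ there is no exception, and we recover Dinh's inequality.
Since $k\mapsto\log\lambda_k$ is concave, the bound improves as $i$ decreases.

For $p=q=k$ and $i=k-1$ there is at most one exception. Thus if
$\lambda_k^2>\lambda_{k-1}\lambda_{k+1}$, then $\lambda_k$ is a simple
eigenvalue on $H^{k,k}$, and all the others have modulus at most
$\sqrt{\lambda_{k-1}\lambda_{k+1}}$. In particular, the simplicity hypothesis
of \cite{DS2} holds for every holomorphic $f$ having one dynamical degree
strictly larger than the rest.

The next case says that at most $h^{1,1}$ eigenvalues on $H^{k,k}$ exceed
$\sqrt{\lambda_{k-2}\lambda_{k+2}}$ in modulus, however large $h^{k,k}$ is.

\begin{ex}
i) If $f^*\omega=q\omega$ for a K\"ahler class $\omega$, then all $\mu_j$
equal $q$ and $d=q^n$. Theorem \ref{A} gives Serre's modulus $q^{k/2}$ in
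degree $k$.

ii) Let $X$ be a product of $n$ elliptic curves, and let $f$ be multiplication
by integers $t_1\ge\dots\ge t_n\ge1$ on the factors. Then
$\lambda_k=(t_1\cdots t_k)^2$. Choose $I,J$ of cardinalities $p,q$ with
$I\cap J=\{1,\dots,i\}$ and $I\cup J=\{1,\dots,p+q-i\}$. The eigenvalue of
$dz_I\wedge d\bar z_J$ is $\sqrt{\lambda_i\lambda_{p+q-i}}$. So each bound of
theorem \ref{B} is attained.

iii) Let $f$ be an automorphism of a threefold. An eigenvalue $\beta$ on $H^2$
outside the principal block satisfies $|\beta|^{-2}=\mu_j$ for some $j$, and
$\mu_j$ is again an eigenvalue on $H^2$. By iteration,
$|\beta|^{(-2)^N}\in\{1,\nu_1,\nu_2,\nu_3\}$ for some $N\ge0$. Compare
\cite{LB}.
\end{ex}

\subsection{Polarized Lefschetz modules}
An $\sl_2$-triple $(\ell,h,\Lambda)$ on a finite dimensional space satisfies
$[h,\ell]=2\ell$, $[h,\Lambda]=-2\Lambda$ and $[\ell,\Lambda]=h$. The operator
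$\Lambda$ is determined by $\ell$ and $h$, and it commutes with every operator
that commutes with both. The Weyl element $w=e^{\ell}e^{-\Lambda}e^{\ell}$
satisfies
\begin{equation}\label{weyl}
w^{-1}\ell w=-\Lambda,\qquad w^{-1}\Lambda w=-\ell,\qquad w^{-1}hw=-h .
\end{equation}
If $x$ is a lowest weight vector of weight $-k$, then $wx=\ell^kx/k!$.

Sesquilinear forms are linear in the first variable. An operator $T$ is
\emph{$Q$-skew} if $Q(Tx,y)+Q(x,Ty)=0$ for all $x,y$.

\begin{defn}\label{def}
A \emph{polarized Lefschetz module} $M=(H,h,Q,V,\KK)$ consists of:
\begin{itemize}
\item a finite dimensional complex vector space $H=\bigoplus_{k\in\Z}H_k$,
with $h$ acting on $H_k$ by $k$;
\item a nondegenerate sesquilinear form $Q$ on $H$;
\item a real subspace $V\subset\End H$ of commuting operators of degree $2$;
\item a nonempty open convex cone $\KK\subset V$.
\end{itemize}
We require two conditions.

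a) The operator $h$ and the elements of $V$ are $Q$-skew.

b) Each $\ell\in\KK$ belongs to an $\sl_2$-triple $(\ell,h,\Lambda)$. If
$w_\ell$ is its Weyl element, the form $g_\ell(x,y):=Q(x,w_\ell y)$ is
Hermitian and positive definite.
\end{defn}

If $V=0$, then $\KK=\{0\}$, and b) says that $h=0$ and that $Q$ is an inner
product.

\subsubsection{The inductive step}\label{constr}
Let $\theta$ lie in the closure $\overline\KK$. As $\theta$ is nilpotent,
there is a unique finite decreasing filtration $G$ of $H$ such that
$\theta G^a\subset G^{a+2}$ for all $a$ and
$\theta^a:\Gr_G^{-a}\overset{\sim}{\to}\Gr_G^a$ for $a\ge0$. This is the
monodromy filtration of $\theta$. It is preserved by every operator commuting
with $\theta$. It is also preserved by every automorphism that conjugates
$\theta$ to a nonzero multiple of itself, hence by $e^{th}$ and by $h$.

Put $H'=\Gr_GH$, and write $\bar T$ for the operator induced on $H'$ by an
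operator $T$ preserving $G$. Let $L_\theta:\Gr^a_G\to\Gr_G^{a+2}$ be induced
by $\theta$, and let $h_\theta$ act on $\Gr_G^a$ by $a$. These two operators
belong to a triple $(L_\theta,h_\theta,\Lambda_\theta)$, with Weyl element
$w_\theta$.

Put $h'=\bar h-h_\theta$, and let $V'$ and $\KK'$ be the images of $V$ and
$\KK$ under $T\mapsto\bar T$. The triple commutes with $h'$ and with $V'$.
Note that $\bar\theta=0$, so $\dim V'<\dim V$ if $\theta\ne0$.

\begin{thm}[Inductive step]\label{step}
Let $M$ be a polarized Lefschetz module.

i) The cone $\overline\KK$ contains no line.

ii) Let $\theta\in\overline\KK$. Then $Q(G^a,G^b)=0$ for $a+b>0$, so $Q$
induces a form $\bar Q$ on $H'$ which pairs $\Gr_G^a$ with $\Gr_G^{-a}$. Put
$Q'(x,y)=\bar Q(x,w_\theta y)$. Then $M'=(H',h',Q',V',\KK')$ is a polarized
Lefschetz module.
\end{thm}

\begin{rem}
Suppose that $H=H^*(X)$ and that $\theta$ is the pull-back of an ample class
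by a morphism of projective varieties. Then $G$ is the perverse filtration, up
to a renumbering in each degree. In this case ii) contains the relative hard
Lefschetz theorem and the polarization on the perverse cohomology groups
\cite{dCM}. The classes $\theta$ used below are in general irrational and come
from no morphism.
\end{rem}

\section{Proof of the decomposition theorem}

\subsection{Proof of theorem \ref{A}}

\subsubsection{The initial module}\label{initial}
Let $H=H^*(X,\C)$, with $H_k=H^{n+k}(X,\C)$. Let $V=H^{1,1}(X,\R)$ act by cup
product, and let $\KK$ be the K\"ahler cone. For $x\in H^{p,q}$ put
\begin{equation}\label{Q}
Q(x,y)=c_{p,q}\int_Xx\wedge\bar y,\qquad
c_{p,q}=(\sqrt{-1})^{p-q}(-1)^{(p+q)(p+q-1)/2}.
\end{equation}
Condition a) holds because $c_{p+1,q+1}=-c_{p,q}$ and $Q$ pairs $H_k$ with
$H_{-k}$.

For $\ell\in\KK$ the triple exists by hard Lefschetz. The operator $\Lambda$
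is $Q$-skew, because minus its $Q$-adjoint also completes $(\ell,h)$ to a
triple. By \eqref{weyl}, the operators $\ell$ and $\Lambda$ are adjoint to
each other for $g_\ell$. So the Lefschetz decomposition is
$g_\ell$-orthogonal, and it suffices to check b) on primitive classes. For
primitive $x,y\in H_{-k}$ we have $g_\ell(x,y)=Q(x,\ell^ky)/k!$, and b) is the
Hodge--Riemann relation. We call this module $M^{(0)}$.

The operator $F^{(0)}=d^{-1/2}f^*$ commutes with $h$ and preserves $Q$. In
particular it is invertible. Conjugation by $F^{(0)}$ acts on $V$ as $f^*$,
and $f^*$ preserves the nef cone $\overline\KK$.

\subsubsection{The induction}\label{induction}
We construct polarized Lefschetz modules
$M^{(j)}=(H^{(j)},h^{(j)},Q^{(j)},V^{(j)},\KK^{(j)})$, each obtained from the
previous one by theorem \ref{step}, together with automorphisms $F^{(j)}$ of
$H^{(j)}$. Thus $V^{(j)}$ is a quotient of $V$, and $\KK^{(j)}$ is the image
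of $\KK$. We require the following properties.

\begin{enumerate}
\item $F^{(j)}$ commutes with $h^{(j)}$ and preserves $Q^{(j)}$. Conjugation
by $F^{(j)}$ acts on $V^{(j)}$ as the map induced by $f^*$.
\item There are commuting triples $(L_i,h_i,\Lambda_i)$ on $H^{(j)}$, for
$i\le j$. They commute with $h^{(j)}$, $V^{(j)}$ and $F^{(j)}$, and
\[
Q^{(j)}(L_ix,y)=Q^{(j)}(x,\Lambda_iy).
\]
\item The operators $h$ and $d^{-1/2}f^*$ of $H$ induce on $H^{(j)}$ the
operators
\[
h^{(j)}+\sum_{i\le j}h_i\qquad\text{and}\qquad
F^{(j)}\prod_{i\le j}\mu_i^{h_i/2}.
\]
\end{enumerate}

Suppose that stage $j-1$ is constructed and that $V^{(j-1)}\ne0$. Let
$\mu_j>0$ be the spectral radius of $f^*$ on $V^{(j-1)}$. The closure of
$\KK^{(j-1)}$ is stable under $f^*$ and has nonempty interior. By theorem
\ref{step} i) it contains no line. For such a cone, the Perron--Frobenius
theorem \cite{Bi} provides a nonzero element $\theta$ with
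$f^*\theta=\mu_j\theta$. Choose a lift $\theta_j\in V$ of $\theta$ in the
generalized eigenspace of $\mu_j$.

Apply theorem \ref{step} ii) to $\theta$. Let $M^{(j)}$ be the resulting
module and $(L_j,h_j,\Lambda_j)$ the new triple. The automorphism $F^{(j-1)}$
conjugates $\theta$ to $\mu_j\theta$, so it preserves $G$. The induced
automorphism $\bar F$ commutes with $h_j$ and $h^{(j)}$, preserves $\bar Q$,
and conjugates $L_j$ to $\mu_jL_j$. The operator $\mu_j^{h_j/2}$ has the same
properties, and it commutes with $V^{(j)}$. Put
\[
F^{(j)}=\bar F\,\mu_j^{-h_j/2}.
\]
This operator commutes with $L_j$ and $h_j$, hence with $\Lambda_j$ and
$w_\theta$. Therefore it preserves $Q^{(j)}$. This proves (1).

The earlier triples commute with $\theta$. So they pass to $H^{(j)}$, where
they commute with the new triple. Their commutation and adjunction relations
are inherited. For the new triple, $L_j$ is $\bar Q$-skew, and \eqref{weyl}
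gives
\[
Q^{(j)}(L_jx,y)=-\bar Q(x,L_jw_\theta y)=\bar Q(x,w_\theta\Lambda_jy)
=Q^{(j)}(x,\Lambda_jy).
\]
This proves (2). Property (3) follows from the definitions of $h^{(j)}$ and
$F^{(j)}$.

The operator acting on $H^{p,q}$ by $p-q$ commutes with $h$, $V$ and $f^*$.
It therefore passes to every stage and commutes with all the operators above.
In particular all the filtrations are bigraded.

\subsubsection{End of the proof}
The dimension of $V^{(j)}$ drops at each step, so $V^{(r)}=0$ for some
$r\le h^{1,1}$. The $\mu_j$ are nonincreasing, since each $V^{(j)}$ is a
quotient of the previous one. At the last stage $h^{(r)}=0$, the form
$Q^{(r)}$ is an inner product, and $U:=F^{(r)}$ is unitary. On
$\Gr:=H^{(r)}$ we obtain
\begin{equation}\label{formula}
f^*=\sqrt d\;U\prod_{j=1}^r\mu_j^{h_j/2},\qquad h=\sum_{j=1}^rh_j,
\end{equation}
where $U$ commutes with the $r$ triples.

Let $\Gr^m$ be the joint eigenspace where $h_j=m_j$ for all $j$. Taking
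successive inverse images of the $r$ filtrations gives the lexicographic
filtration $\Fil$, whose graded pieces are the $\Gr^m$.

The class $\theta_j$ preserves the first $j-1$ filtrations and shifts the
$j$-th by $2$. The operator $L_j$ that it then induces preserves the later
filtrations. This proves i). Statement ii) holds in any representation of
$\sl_2^{\,r}$. Statement iii) follows from (2) and \eqref{formula}, because
$h_j=[L_j,\Lambda_j]$ is self-adjoint. \qed

\subsection{Proof of corollary \ref{blocks}}
Decompose $\Gr$ into joint eigenspaces of $U$ and of the operator $p-q$, and
then into irreducible representations of $\sl_2^{\,r}$. Consider a summand
with lowest weight $-a$. It has a basis $L^bx$, $0\le b_j\le a_j$, where
$L^b=\prod L_j^{b_j}$ and $x$ has some type $(p,q)$ with $p+q=n-|a|$. By
\eqref{formula}, $f^*x=\beta x$ with $|\beta|^2=d\mu^{-a}$, and
$f^*L^bx=\beta\mu^bL^bx$. \qed

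\section{Proof of the purity theorem}

\subsection{Proof of proposition \ref{principal}}
Fix a K\"ahler class $\omega$ and put $\omega_N=(f^N)^*\omega$. This class is
K\"ahler, since the linear automorphism $f^*$ maps the nef cone into itself,
hence its interior into its interior. We use the standard formula
\begin{equation}\label{growth}
\lambda_k=\lim_{N\to\infty}\Bigl(\int_X\omega_N^k\,\omega^{n-k}\Bigr)^{1/N}
\end{equation}
(see \cite{DS2}). The principal block has $\beta=1$, so
$\nu_1\cdots\nu_n=d=\lambda_n$. As $\lambda_0=1$, it is enough to prove that
$\lambda_{k+1}/\lambda_k\le\nu_{k+1}$ for $0\le k<n$.

We need an inequality of Siu type; compare \cite{HX}. Integral signs are
omitted.

\begin{lem}\label{siu}
For K\"ahler classes $A,\omega,\eta_1,\dots,\eta_k$ with $k<n$,
\[
\frac{A^{k+1}\omega^{n-k-1}}{A^k\omega^{n-k}}\le
2^k\,\frac{\eta_1\cdots\eta_k\,A\,\omega^{n-k-1}}
{\eta_1\cdots\eta_k\,\omega^{n-k}} .
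\]
\end{lem}

\begin{proof}
Let $\Omega$ be a product of $n-2$ K\"ahler classes. The form
$(x,y)=xy\Omega$ on $V$ has signature $(1,h^{1,1}-1)$ \cite{DN}. For a
K\"ahler class $\eta$, write $\eta=sA+\eta'$ and $\omega=tA+\omega'$ with
$\eta',\omega'$ orthogonal to $A$. Then $s,t>0$,
$-(\eta',\eta')\le s^2(A,A)$ and $-(\omega',\omega')\le t^2(A,A)$. By
Cauchy--Schwarz, $(\eta,\omega)\le2st(A,A)$. Equivalently,
\[
\frac{(A,A)}{(A,\omega)}\le2\,\frac{(\eta,A)}{(\eta,\omega)} .
\]
Apply this $k$ times, replacing one factor $A$ by an $\eta_i$ each time.
\end{proof}

Let $\vartheta_1,\dots,\vartheta_n$ be the list in which each $\theta_j$ is
repeated $a_j$ times. Define multilinear forms on $V$ by
\[
J_k(\eta_1,\dots,\eta_{n-k})=
\int_X\vartheta_1\cdots\vartheta_k\,\eta_1\cdots\eta_{n-k}.
\]
Put $k_j=a_1+\dots+a_j$, and let $1_j\in H^{(j)}$ be the nonzero element
defined by $1\in H^0(X)$. We claim that
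\begin{equation}\label{J}
J_{k_j}(\eta_1,\dots,\eta_{n-k_j})=a_1!\cdots a_j!\;
Q^{(j)}\bigl(1_j,\ \eta_1\cdots\eta_{n-k_j}1_j\bigr).
\end{equation}
For $j=0$ this is \eqref{Q}. For $j\ge1$, the element
$y=\eta_1\cdots\eta_{n-k_j}1_j$ is killed by $\Lambda_j$ and has $h_j$-weight
$-a_j$. So the $j$-th Weyl element sends $y$ to $L_j^{a_j}y/a_j!$. Formula
\eqref{J} now follows by induction from the definition of $Q^{(j)}$. Taking
$j=r$, we see that the number $J_n$ is positive.

Let $k_{j-1}\le k<k_j$, so that $\vartheta_{k+1}=\theta_j$ and
$\nu_{k+1}=\mu_j$. By \eqref{J}, the form $J_k$ depends only on the images of
its arguments in $V^{(j-1)}$. This has two consequences.

First, $\mu_j$ is the spectral radius of $f^*$ on $V^{(j-1)}$, so
\begin{equation}\label{Jgrowth}
\limsup_{N\to\infty}|J_k(\omega_N,\omega,\dots,\omega)|^{1/N}\le\nu_{k+1}.
\end{equation}

Second, the image of $\vartheta_{k+1}$ in $V^{(j-1)}$ is a limit of images of
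K\"ahler classes. So $J_{k+1}$ is a limit of forms $J_k(\eta,\cdot)$ with
$\eta$ K\"ahler. By induction, every $J_k$ is a limit of forms obtained by
inserting $k$ K\"ahler classes in the intersection product.

In particular $J_k$ is nonnegative on K\"ahler classes. If
$J_k(\omega,\dots,\omega)$ were zero, then $J_k$ would vanish on all K\"ahler
classes, since each is dominated by a multiple of $\omega$. This would give
$J_k=0$ and $J_n=0$. Hence $J_k(\omega,\dots,\omega)>0$.

We can therefore pass to the limit in lemma \ref{siu} with $A=\omega_N$:
\[
\frac{\omega_N^{k+1}\omega^{n-k-1}}{\omega_N^k\omega^{n-k}}\le
2^k\,\frac{J_k(\omega_N,\omega,\dots,\omega)}{J_k(\omega,\dots,\omega)} .
\]
By \eqref{growth} and \eqref{Jgrowth}, we get
$\lambda_{k+1}/\lambda_k\le\nu_{k+1}$. \qed

\subsection{Proof of theorem \ref{B}}
The ring structure of $H^*(X)$ enters through the next lemma.

\begin{lem}\label{mono}
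Let $b\in\N^r$ be such that $L^b\ne0$ on $\Gr$. Then
\[
\mu^b\le\lambda_{|b|}\qquad\text{and}\qquad d\,\mu^{-b}\le\lambda_{n-|b|}.
\]
\end{lem}

\begin{proof}
The operator $L^b$ is induced by cup product with the class
$\prod\theta_j^{b_j}\in H^{|b|,|b|}$, so this class is nonzero. Since $f^*$ is
a ring homomorphism, the class is a generalized eigenvector for the eigenvalue
$\mu^b$. By Poincar\'e duality, $d\mu^{-b}$ is then an eigenvalue on
$H^{n-|b|,n-|b|}$.
\end{proof}

Put $k=p+q$ and $s_0=\max(0,k-n)$. Let $Y\subset\Gr$ be the part of type
$(p,q)$. Let $Y^+$ be the sum of the spaces $Y\cap\Gr^m$ for which
$\rho(m)^2>\lambda_i\lambda_{k-i}$. By theorem \ref{A} iii), the number of
exceptions in theorem \ref{B} is $\dim Y^+$.

Put $L=\sum L_j$ and $\Lambda=\sum\Lambda_j$. Together with $h$ they form a
triple. Its Weyl element $w$ is the product of the $r$ Weyl elements, so it
maps $\Gr^m$ onto $\Gr^{-m}$. The operator $\Lambda^{i+1}$ sends $Y$ to a
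space of dimension $h^{p-i-1,q-i-1}$. It therefore suffices to prove
\begin{equation}\label{inj}
Y^+\cap\ker\Lambda^{i+1}=0 .
\end{equation}
For $s_0\le s\le i$, consider the endomorphism of $Y$ given by
\[
T_s=w^{-1}L^{\,n-k+s}\Lambda^s .
\]

\subsubsection{The crucial vanishing}
We claim that $\langle T_sx,y\rangle=0$ for all $x,y\in Y^+$.

We may assume $x\in\Gr^m$ and $y\in\Gr^{m'}$. The operator $T_s$ is a linear
combination of terms $w^{-1}L^{b'}\Lambda^b$, with multi-indices satisfying
$|b|=s$ and $|b'|=n-k+s$. Suppose that one term gives a nonzero contribution.
Then $L^{b'}\ne0$, and $L^b\ne0$ because it is the adjoint of $\Lambda^b$.
Comparing weights, we find $m+m'=2b-2b'$. By lemma \ref{mono},
\[
\rho(m)\rho(m')=\mu^b\cdot d\mu^{-b'}\le\lambda_s\lambda_{k-s}
\le\lambda_i\lambda_{k-i}.
\]
The last inequality holds because $s\le i\le k/2$ and $\log\lambda_j$ is
concave in $j$ (proposition \ref{principal}). This contradicts the definition
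of $Y^+$, and the claim follows.

\subsubsection{Polarization}
The Lefschetz decomposition for $L$ reads $Y=\bigoplus_{u\ge s_0}Y_u$, where
$Y_u$ is the image under $L^u$ of the primitive part of type $(p-u,q-u)$. We
have
\[
Y\cap\ker\Lambda^{i+1}=\bigoplus_{s_0\le u\le i}Y_u .
\]
The operator $T_s$ acts on $Y_u$ by a scalar. This scalar is zero if $u<s$.
If $u\ge s$ it is nonzero, because $L^{n-k+u}$ is injective on primitive
elements of degree $k-2u$.

The square matrix of these scalars, for $s_0\le s,u\le i$, is thus triangular
and invertible. So some linear combination of $T_{s_0},\dots,T_i$ is the
identity on $Y\cap\ker\Lambda^{i+1}$. For $x\in Y^+\cap\ker\Lambda^{i+1}$, the
claim then gives $\langle x,x\rangle=0$. This proves \eqref{inj} and the
theorem. \qed

\begin{rem}
For a product of power maps on $(\PP^1)^n$, the space $Y^+$ is spanned by a
family of $p$-element sets, any two of which share more than $i$ elements. The
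argument above then reduces to the linear algebra method for intersecting
families of sets, as in \cite{FF}.
\end{rem}

\section{The Hodge metric near the boundary of the cone}

In this section $M$ is any polarized Lefschetz module, and we prove theorem
\ref{step}. Following Schmid \cite{Sc}, we recover the monodromy filtration
from the growth of the Hodge metric.

\subsection{Variation of the metric}
Fix bases of the spaces $H_k$, and define a polynomial function on $V$ by
\[
\Delta(\ell)=\prod_{k>0}\det\bigl(\ell^k:H_{-k}\to H_k\bigr)^k .
\]
It has no zero on $\KK$. For a given $\ell\in\KK$, we write $T^\dagger$ for
the $g_\ell$-adjoint of $T$, and we put $\|T\|^2=\tr(TT^\dagger)$.

\begin{lem}\label{var}
Let $\ell\in\KK$, with triple $(\ell,h,\Lambda)$. Let $\eta\in V$ and put
$D=[\eta,\Lambda]$.

i) We have $\ell^\dagger=\Lambda$, $h^\dagger=h$ and $D^\dagger=D$. The linear
map $\varphi:\sl_2\to\End H$ which sends the standard triple to
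$(\eta,D,\eta^\dagger)$ is $\sl_2$-equivariant. In particular,
\begin{equation}\label{br}
[D,\ell]=2\eta,\qquad[D,\Lambda]=-2\eta^\dagger,\qquad[\ell,\eta^\dagger]=D .
\end{equation}

ii) At $t=0$ we have $\frac{d}{dt}g_{\ell+t\eta}(x,y)=-g_\ell(Dx,y)$.

iii) At $t=0$ we have $\frac{d^2}{dt^2}\log|\Delta(\ell+t\eta)|=-\|\eta\|^2$.
\end{lem}

\begin{proof}
i) Write $w=w_\ell$. As in \ref{initial}, $\Lambda$ is $Q$-skew, and hence so
is $D$. Every $Q$-skew operator $T$ satisfies $T^\dagger=-w^{-1}Tw$, by the
definition of $g_\ell$. With \eqref{weyl} this gives $\ell^\dagger=\Lambda$
and $h^\dagger=h$.

In $\End H$, the element $\eta$ has weight $2$ and is killed by
$[\ell,\cdot\,]$. So there is an equivariant map $\varphi$ sending the raising
element of $\sl_2$ to $\eta$. It sends the Cartan element to
$[\eta,\Lambda]=D$. By \eqref{weyl}, it sends the lowering element to
$-w^{-1}\eta w=\eta^\dagger$, and $-w^{-1}Dw=D$.

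ii) The operator $u_t=1+tD/2$ commutes with $h$. By \eqref{br},
$u_t\ell u_t^{-1}=\ell+t\eta+O(t^2)$. The lowering operator depends smoothly
on the raising operator. So, to first order, the triple and the Weyl element
of $\ell+t\eta$ are conjugate by $u_t$ to those of $\ell$. Their derivatives
at $t=0$ are
\[
\dot\Lambda=\tfrac12[D,\Lambda]=-\eta^\dagger,\qquad
\dot w=\tfrac12[D,w]=-wD .
\]
The second formula gives ii).

iii) By the same conjugation, the logarithmic derivative of $\Delta$ at $\ell$
in the direction $\eta$ is
\[
\tfrac12\sum_{k>0}k\bigl(\tr D|_{H_k}-\tr D|_{H_{-k}}\bigr)
=\tfrac12\tr(hD)=\tr(\eta\Lambda).
\]
This holds at every point of $\KK$. Differentiating once more gives
$\tr(\eta\dot\Lambda)=-\|\eta\|^2$.
\end{proof}

\subsubsection{Proof of theorem \ref{step} i)}
Suppose that $\eta$ and $-\eta$ lie in $\overline\KK$, and let $\ell\in\KK$.
Then $\ell+t\eta\in\KK$ for all real $t$. By lemma \ref{var} iii), the
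function $\log|\Delta(\ell+t\eta)|$ is concave on $\R$, so it cannot tend to
$+\infty$ at both ends. Hence the polynomial $\Delta(\ell+t\eta)$ is constant.
The same lemma then gives $\eta=0$. \qed

\subsection{Proof of theorem \ref{step} ii)}
Fix $\omega\in\KK$. For real $s>0$ put
\[
\eta_s=s^2\omega,\qquad \ell_s=\theta+\eta_s\in\KK .
\]
Let $\Lambda_s$, $w_s$ and $g_s$ be the lowering operator, the Weyl element
and the metric of $\ell_s$. Put $D_s=[\eta_s,\Lambda_s]$. All of these are
rational functions of $s^2$.

\subsubsection{The lattice of bounded sections}
Let $\OO=\C\{s\}$ be the ring of convergent power series. We regard elements
of $H\otimes\OO[s^{-1}]$ as functions of small $s>0$. Let $\LL$ be the set of
those whose $g_s$-norm stays bounded as $s\to0$.

The Gram--Schmidt process gives a $g_s$-orthogonal frame whose squared norms
are positive rational functions of $s^2$. Their square roots lie in
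$\OO[s^{-1}]$. Hence there is an orthonormal frame $\mathbf e$ in
$H\otimes\OO[s^{-1}]$, and it is an $\OO$-basis of $\LL$.

The space $E=\LL/s\LL$ inherits an inner product. A meromorphic family of
operators of bounded norm preserves $\LL$ and induces an operator on $E$,
which we mark with the subscript $0$. This reduction respects products and
adjoints.

We have $\|\ell_s\|^2=\tr(\ell_s\Lambda_s)=\frac12\tr h^2$. So $h$, $\ell_s$,
$\Lambda_s$ and $w_s^{\pm1}$ are bounded. With $t=s^2$, lemma \ref{var} iii)
gives
\[
\|\eta_s\|^2=-t^2\frac{d^2}{dt^2}\log|\Delta(\theta+t\omega)| .
\]
This is bounded near $t=0$, because $\Delta(\theta+t\omega)$ is a nonzero
polynomial. Thus $\eta_s$, $\theta=\ell_s-\eta_s$ and $D_s$ are bounded too.

\begin{lem}\label{lattice}
The derivation $\delta=s\,d/ds$ preserves $\LL$. The operator $\delta_0$ that
it induces on $E$ satisfies $\delta_0+\delta_0^\dagger=2D_0$.
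\end{lem}

\begin{proof}
Write $\delta\mathbf e=\mathbf e\,\Omega$. We have $\delta\ell_s=2\eta_s$.
Differentiate the orthonormality relations and use lemma \ref{var} ii). We
find that $\Omega+{}^t\overline\Omega$ is the matrix of $2D_s$, which is
bounded.

Suppose that $\Omega$ has a pole of order $c\ge1$. Its leading coefficient $C$
is then skew-Hermitian and nonzero, so $C$ is not nilpotent. For every
$N\ge1$,
\[
\delta^N\mathbf e=\mathbf e\,s^{-Nc}\bigl(C^N+O(s)\bigr).
\]
So the pole orders of the $\delta^N\mathbf e$ are unbounded. This is
impossible, because $\delta$ does not increase pole orders in a constant basis
of $H$. Hence $\Omega$ has no pole, and $\Omega(0)$ is the matrix of
$\delta_0$.
\end{proof}

For large $N$, the lattice $\LL$ lies between $s^NH\otimes\OO$ and
$s^{-N}H\otimes\OO$. On the quotient of these two lattices, $\delta$ is
diagonalizable with eigenspaces $s^aH$. Since $\LL$ is stable under $\delta$,
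we obtain
\[
\LL=\sum_as^aP_a\otimes\OO,\qquad P_a:=\{x\in H:\ s^ax\in\LL\}.
\]
The $P_a$ form an increasing filtration. The maps $x\mapsto s^ax$ identify
$\bigoplus_aP_a/P_{a-1}$ with $E$, and $\delta_0$ acts on $P_a/P_{a-1}$ by
$a$.

The boundedness of $h$, $\theta$ and $s^2\omega$ means that $h$ and $\theta$
preserve $P_a$, and that $\omega P_a\subset P_{a+2}$. Therefore
\begin{equation}\label{comm}
[\delta_0,h_0]=0,\qquad[\delta_0,\theta_0]=0,\qquad[\delta_0,\eta_0]=2\eta_0 .
\end{equation}

\subsubsection{Two commuting triples}

\begin{lem}\label{two}
We have $\delta_0=D_0$. Moreover $(\eta_0,\delta_0,\eta_0^\dagger)$ and
$(\theta_0,h_0-\delta_0,\theta_0^\dagger)$ are commuting $\sl_2$-triples on
$E$, with sum $(\ell_0,h_0,\Lambda_0)$.
\end{lem}

\begin{proof}
By lemma \ref{lattice}, the operator $R=\delta_0-D_0$ is skew-adjoint. By
\eqref{br} and \eqref{comm} it commutes with $\ell_0$ and $h_0$, hence with
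$\Lambda_0$. We first show that $\xi:=[R,\eta_0]$ vanishes.

Let $\varphi:\sl_2\to\End E$ be the equivariant map with values
$(\eta_0,D_0,\eta_0^\dagger)$, obtained from lemma \ref{var} i) by reduction.
Then $\psi=[R,\varphi]$ is also equivariant, with values
$(\xi,[R,D_0],\xi^\dagger)$.

For three equivariant maps $\varphi_1,\varphi_2,\varphi_3$, consider the
trilinear form
\[
\tau(\varphi_1,\varphi_2,\varphi_3):\ (x,y,z)\longmapsto
\tr\bigl(\varphi_1(x)\,[\varphi_2(y),\varphi_3(z)]\bigr).
\]
It is an invariant trilinear form on $\sl_2$, hence a multiple of the
determinant. The determinant and the expression $\tr(A[B,C])$ are both
invariant under cyclic permutations. So $\tau$ is invariant under cyclic
permutations of the $\varphi_i$.

The trace of a commutator with $R$ is zero, which gives
\[
\tau(\psi,\varphi,\varphi)+\tau(\varphi,\psi,\varphi)
+\tau(\varphi,\varphi,\psi)=0 .
\]
Hence $\tau(\varphi,\varphi,\psi)=0$. In particular
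$\tr([D_0,\eta_0]\,\xi^\dagger)=\tr(D_0[\eta_0,\xi^\dagger])=0$.

By \eqref{comm}, $\xi=2\eta_0-[D_0,\eta_0]$. Therefore
\[
\|\xi\|^2=2\tr(\eta_0\xi^\dagger)=2\tr\bigl(R\,[\eta_0^\dagger,\eta_0]\bigr).
\]
The right side is the trace of the product of a skew-adjoint operator and a
self-adjoint one, so it is purely imaginary. Thus $\xi=0$.

It follows that $R$ commutes with $D_0=[\eta_0,\Lambda_0]$. So
$\delta_0=D_0+R$ is normal. Its eigenvalues are real, hence $R=0$.

Now put $S=[\theta_0,\eta_0^\dagger]$. By \eqref{br},
$S=D_0-[\eta_0,\eta_0^\dagger]$, so $S$ is self-adjoint. As $\delta_0$ is
self-adjoint, \eqref{comm} gives $[\delta_0,S]=-2S$. Taking adjoints gives
$[\delta_0,S]=2S$. Hence $S=0$.

This shows that $(\eta_0,\delta_0,\eta_0^\dagger)$ is a triple and that
$\theta_0$ commutes with it. So does $\theta_0^\dagger$, by adjunction.
Subtracting this triple from $(\ell_0,h_0,\Lambda_0)$ gives the other one.
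\end{proof}

\subsubsection{Identification of the limit}
The subspaces $P_a$ are graded, since $h$ preserves them. Put
\[
\widetilde G^b=\bigoplus_kP_{k-b}\cap H_k .
\]
This is a decreasing filtration with
$\theta\widetilde G^b\subset\widetilde G^{b+2}$. Its $b$-th graded piece is
the eigenspace of $h_0-\delta_0$ in $E$ for the eigenvalue $b$, and $\theta$
induces $\theta_0$.

By lemma \ref{two} and the uniqueness of the monodromy filtration,
$\widetilde G=G$. In the notation of \ref{constr}, we get
\[
E=H',\qquad\theta_0=L_\theta,\qquad\delta_0=h',\qquad\eta_0=\bar\omega .
\]

The form $Q(x,y)=g_s(x,w_s^{-1}y)$ is bounded on $\LL$. Let
$x\in G^a\cap H_k$ and $y\in G^b\cap H_{-k}$. Then $s^{k-a}x$ and $s^{-k-b}y$
lie in $\LL$, so $s^{-a-b}Q(x,y)$ is bounded. Hence $Q(G^a,G^b)=0$ for
$a+b>0$, and the limit of $Q$ on $E$ is $\bar Q$.

By lemma \ref{two}, the Weyl element $w_0$ is the product
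$w_\theta w_{\bar\omega}$, where $w_{\bar\omega}$ is the Weyl element of the
triple containing $\bar\omega$ and $h'$. So the inner product of $E$ is
\[
\bar Q(x,w_0y)=\bar Q(x,w_\theta w_{\bar\omega}y)=Q'(x,w_{\bar\omega}y).
\]
This is condition b) of definition \ref{def} for $\bar\omega$. The data
$H',h',Q'$ do not depend on $\omega$, and $\omega\in\KK$ was arbitrary. So b)
holds on all of $\KK'$.

Finally, $h'$ and the elements of $V'$ are $\bar Q$-skew and commute with
$w_\theta$. Hence they are $Q'$-skew, which is condition a). \qed

\section{Complement on intersection cohomology}

\begin{cor}
Let $X$ be an irreducible normal complex projective variety of dimension $n$,
and let $f:X\to X$ be a finite surjective morphism of degree $d$. Theorem
\ref{A} and corollary \ref{blocks} hold for $IH^*(X,\C)$. The $\theta_j$ are
real classes of Cartier divisors, and $r$ is at most the Picard number.
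\end{cor}

\begin{proof}
The argument of section 2 applies once we have the initial module and the
operator $F^{(0)}$.

We use the following known result. The space $IH^*(X)$ carries pure Hodge
structures, and it satisfies hard Lefschetz and the Hodge--Riemann relations
for every real ample class. For rational classes this is in \cite{Sa,dCM}. A
real ample class is the restriction of a K\"ahler class under an embedding of
$X$ in a product of projective spaces, and this case is covered by \cite{Mo}.

Define $Q$ by \eqref{Q}, using the intersection pairing. Let $V$ be the image
of the space of real divisor classes in $\End IH^*(X,\C)$, and let $\KK$ be
the image of the ample cone. As in \ref{initial}, these data form a polarized
Lefschetz module.

Since $f$ is finite, $f_*IC_X$ is the intermediate extension of the local
system $f_*\mathbb Q$ from a dense open set. The inclusion of the constant
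local system extends to a morphism of Hodge modules $IC_X\to f_*IC_X$, which
defines $f^*$ on $IH^*(X)$. The composite of this morphism with its Verdier
dual is multiplication by $d$, since this is true on the open set. Hence
$d^{-1/2}f^*$ preserves $Q$.

Moreover $f^*(\eta x)=f^*\eta\cdot f^*x$ for every divisor class $\eta$, and
$f^*$ preserves ampleness. So $F^{(0)}=d^{-1/2}f^*$ has the properties
required in \ref{induction}.
\end{proof}

\end{document}
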